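\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{quest}[lemma]{Question}
\newtheorem{example}[lemma]{Example}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{claim}{Claim}

\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ct}{ct}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Irrational stable commutator length]{Irrational stable commutator length\\ in hyperbolic $3$-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that stable commutator length takes irrational values on the
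figure-eight knot group and on the fundamental groups of certain closed
hyperbolic $3$-manifolds. Hence Calegari's rationality theorem for free
groups extends neither to hyperbolic groups nor to $3$-manifold groups.
The values are computed exactly, and every real quadratic field occurs.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Bounded cohomology carries a semi-norm, and many of its applications
depend on the values of this semi-norm. In degree~$2$, these values are
tied to an elementary invariant:

\begin{defi}\label{defi:scl}
Let $G$ be a group and let $g \in [G,G]$. The \emph{commutator
length}~$\cl(g)$ is the least number of commutators with product~$g$.
The \emph{stable commutator length} of~$g$ is
$\scl_G(g) := \lim_{n\to\infty} \cl(g^n)/n$.
\end{defi}

Stable commutator length is dual to the kernel of the comparison map
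$\HH^2_b(G;\R) \to \HH^2(G;\R)$~\cite{Bavard}. Up to a factor~$4$, it is
also the stable version of the $\ell^1$-filling norm that appears in the
uniform boundary condition~\cite{MM,scl}. There are many groups in
which all fillings are uniformly cheap. Fournier-Facio, L\"oh and
Moraschini showed that this holds for binate groups in all
degrees~\cite{FFLM}, and the questions they raised on Thompson groups
have since been answered~\cite{Monod,Andritsch}. For groups with
non-trivial bounded cohomology, the basic problem is to find the exact
cost of a filling.

Gromov asked whether stable commutator length is always rational in
finitely presented groups~\cite{Gromov}. Calegari proved that it is in
free groups~\cite{rational}, and this was extended to free products of
abelian groups and to many graphs of groups~\cite{sails,Chen}. On the
other hand, Zhuang found transcendental values in finitely presented
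groups~\cite{Zhuang}, and Fournier-Facio and Lodha found algebraic
irrational ones~\cite{FFL}. These examples come from rotation numbers in
Thompson-like groups, which are far from negatively curved. This left
the question whether rationality holds for hyperbolic groups, or for
$3$-manifold groups. Spectral gaps are known for both
classes~\cite{CF,CH}, but to our knowledge no irrational value was known
in either. We answer both questions in the negative:

\begin{thm}[Theorem~\ref{thm:closed}]\label{thm:intro:closed}
For every real quadratic field~$\mathbb K$, there exist a closed
orientable hyperbolic $3$-manifold~$M$ and an element
$g \in [\pi_1(M),\pi_1(M)]$ with $\scl(g) \in \mathbb K \setminus \Q$.
\end{thm}

In particular, no surface realises the stable commutator length of
such an element. This contrasts with the Thurston norm, which is
integral and is always realised by a surface. The case of closed surface
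groups is not settled here (Question~\ref{q:surface}).

\subsection*{Once-punctured torus bundles}

The closed examples are obtained from cusped ones, where the phenomenon
already occurs in the simplest hyperbolic knot complement:

\begin{thm}[Theorem~\ref{thm:main}]\label{thm:intro:cusped}
Let $\Gamma$ be the fundamental group of a once-punctured torus bundle
over the circle with monodromy in~$\mathrm{SL}_2(\Z)$ of trace greater
than~$2$. Then $\scl_\Gamma$ takes irrational values. If $\Gamma$ is the
figure-eight knot group, then for all sufficiently large~$N \in \N$ there
is an explicit element $g \in [\Gamma,\Gamma]$ with
\[ \scl_\Gamma(g) = N^2 - \frac12 + \frac{N+1}{2\sqrt5}. \]
\end{thm}

\subsection*{Application to simplicial volume}

Let $G$ be a finitely presented group with $\HH_2(G;\R) \cong 0$ and let
$g \in [G,G]$. Heuer and L\"oh proved that $48 \cdot \scl_G(g)$ is the
simplicial volume of an oriented closed connected
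$4$-manifold~\cite{HL}. This applies to knot groups, and so we obtain:

\begin{cor}
For all sufficiently large~$N \in \N$, there is an oriented closed
connected $4$-manifold with simplicial volume
$48N^2 - 24 + 24(N+1)/\sqrt5$.
\end{cor}

\subsection*{Strategy of the proof}

As for binate groups, the cheap fillings come from a conjugation. In a
fibred $3$-manifold, a long loop that follows the stable or the unstable
lamination of the monodromy is conjugate to a short loop. It can thus be
filled at negligible cost, and its subwords have irrational frequencies.

We construct an element~$g$ such that filling~$g$ amounts to choosing
positive words in two letters $a$ and~$b$, filling these, and collecting
a reward of~$1/N$ for each subword~$ba$. The two laminations collect an
irrational reward for free. A counting quasimorphism shows that every
further subword~$ba$ has a definite cost, which exceeds the reward if $N$
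is large.

Several tools come from earlier work. We use Culler's
fatgraphs~\cite{Culler}, the decomposition of surfaces in free
products~\cite{sails,Chen}, and the cutting of surfaces along the fibre
of a mapping torus~\cite{CWsurface,CH}. The quasimorphism is of the type
introduced by Brooks and by Epstein--Fujiwara~\cite{Brooks,EF}. The idea
of forcing a pairing in a fatgraph by small cancellation words is due to
Calegari and Walker~\cite{CWiso}.

\subsection*{Organisation of this article}

Section~\ref{s:scl} collects the facts on stable commutator length that
we need. In Section~\ref{s:qm}, we construct the quasimorphism. The main
computation is carried out in Section~\ref{s:main}, and closed manifolds
are treated in Section~\ref{s:closed}. Appendix~\ref{appx} contains a
lemma on cancellation in free groups.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Stable commutator length}\label{s:scl}

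We recall the topological description of stable commutator
length~\cite[Chapter~2]{scl}.

\subsection{Admissible surfaces}

Let $G$ be a group and let $c = \sum_i t_i g_i$ be a rational combination
of elements of~$G$ that is trivial in~$\HH_1(G;\Q)$. Reading $-g$
as~$g^{-1}$, we may assume that all~$t_i$ are positive. An
\emph{admissible surface of degree~$n$} for~$c$ is a compact oriented
surface~$S$ with a map to~$BG$ such that each boundary component
represents a positive power of some~$g_i$, and the exponents of~$g_i$ add
up to~$nt_i$. Then
\[ \scl_G(c) = \inf_S \frac{-\chi^-(S)}{2n}, \]
where $\chi^-$ is the Euler characteristic of the union of the components
that are not discs or spheres. This extends Definition~\ref{defi:scl}.
It is homogeneous, subadditive, invariant under conjugation of each
term, and it does not increase under homomorphisms. We use two further
standard facts:
\begin{enumerate}
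\item[(S1)] If $H \leq G$ has finite index~$k$ and $g \in G$ permutes the
cosets of~$H$ transitively, then $\scl_H(g^k) = k \cdot \scl_G(g)$.
\item[(S2)] Let $\psi$ be a homogeneous quasimorphism on~$G$ with
defect~$D$, and let $T \to BG$ be a compact oriented surface without disc
or sphere components. Then the sum of the values of~$\psi$ on the
boundary components of~$T$ is at most~$-D\chi(T)$.
\end{enumerate}

\subsection{Fatgraphs}

Let $T$ be a compact oriented surface with a map to the rose of a free
group. A \emph{compression} cuts $T$ along a simple closed curve with
null-homotopic image and caps off the two new boundary circles.

\begin{lemma}[\cite{Culler}]\label{lem:culler}
After homotopies, finitely many compressions, and the removal of closed
components, each boundary circle of~$T$ with trivial label bounds a disc
component, and the rest of~$T$ is a fatgraph.
\end{lemma}

Here, a \emph{fatgraph} is a thickened graph whose boundary circles spell
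cyclically reduced words. The vertices of valence at least~$3$ give
\emph{corners} on the boundary. A boundary interval without a corner in
its interior faces, across a band, a boundary interval that spells the
inverse word. A vertex of valence~$v \geq 3$ contributes $v$ corners, and
it contributes $v/2-1$ to~$-\chi$. Hence a fatgraph~$T$ has at most
$-6\chi(T)$ corners.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A quasimorphism adapted to the monodromy}\label{s:qm}

In this section, we show that words with more subwords~$ba$ than the two
laminations are detected by a quasimorphism, uniformly under iteration
of the monodromy.

\subsection{The monodromy}

Let $F$ be the free group on $p$ and~$q$, and let
$\kappa := pqp^{-1}q^{-1}$. The automorphisms
\[ L \colon p \mapsto p,\ q \mapsto qp
   \qquad\text{and}\qquad
   R \colon p \mapsto pq,\ q \mapsto q \]
fix~$\kappa$. We fix a composition $\Phi = L \circ \dots \circ R$ of
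copies of $L$ and~$R$ that begins with~$L$ and ends with~$R$. We identify
$\HH_1(F;\R)$ with~$\R^2$ via $p = (1,0)$ and $q = (0,1)$, and write $A$
for the matrix of~$\Phi$. Every matrix in~$\mathrm{SL}_2(\Z)$ of trace
greater than~$2$ is conjugate to such an~$A$. By Nielsen's theorem, the
linear map~$A$ of the punctured torus $(\R^2 \setminus \Z^2)/\Z^2$
induces~$\Phi$ up to an inner automorphism.

Let $\lambda > 1$ be the larger eigenvalue of~$A$. There are linear forms
$X$ and~$Y$ with $X \circ A = \lambda X$ and $Y \circ A = \lambda^{-1} Y$
such that
\begin{equation}\label{eq:signs}
X(p) > X(q) > 0 \qquad\text{and}\qquad Y(p) > 0 > Y(pq).
\end{equation}
Indeed, $X$ is positive on $p$ and~$q$ by the Perron--Frobenius theorem,
and $X(p) > X(q)$ because $\Phi$ ends with~$R$. The kernel of~$Y$ is the
expanding line. It lies strictly between $(1,0)$ and $(1,1)$ because
$\Phi$ begins with~$L$.

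We also use the basis
\[ a := pq, \qquad b := q^{-1} \]
of~$F$, and we write $(v_a,v_b)$ for the coordinates of~$v \in \R^2$ in
this basis. By~\eqref{eq:signs}, we have $X(a) > 0 > X(b)$ and
$Y(a) < 0 < Y(b)$, while both forms are positive on~$ab = p$. Therefore
the slopes~$v_b/v_a$ of the expanding and the contracting line satisfy
$0 < \sigma < 1 < \sigma'$. They are conjugate quadratic irrationals.

Let $\ell$ be the linear form that agrees with $\min(v_a,v_b)$ on the
vectors with coordinates $(1,\sigma)$ and~$(1,\sigma')$, and let
$\theta := \ell(ab)$. Solving for~$\ell$ gives
\begin{equation}\label{eq:theta}
1 - \theta = \frac{(1-\sigma)(\sigma'-1)}{\sigma'-\sigma} \in (0,1).
\end{equation}
The numerator is rational and the denominator is not, so
$\theta \in \Q(\lambda) \setminus \Q$. The forms $v_a - \ell(v)$ and
$v_b - \ell(v)$ are positive on~$p$ and have the same kernels as $X$
and~$Y$, respectively. After rescaling $X$ and~$Y$ by positive factors, we
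thus have
\begin{equation}\label{eq:min}
\min(v_a,v_b) = \ell(v) + \min\bigl(X(v),Y(v)\bigr).
\end{equation}

\begin{example}\label{ex:eight}
For $\Phi = L \circ R$, the group $F \rtimes_\Phi \Z$ is the figure-eight
knot group. Here $\sigma' = \sigma^{-1} = (3+\sqrt5)/2$ and
$1-\theta = 1/\sqrt5$.
\end{example}

An \emph{$(a,b)$-word} is a non-empty word in $a$ and~$b$, without
inverses. For such a word~$w$, let $s(w)$ be the number of occurrences
of~$ba$ in~$w$, read cyclically. Our goal is the following:

\begin{prop}\label{prop:qm}
There is a homogeneous quasimorphism~$\psi$ on~$F$ such that for
all~$k \geq 0$:
\begin{enumerate}
\item We have $\psi(\kappa) = \psi(\Phi^k(a)) = \psi(\Phi^k(q)) = 0$;
\item For every $(a,b)$-word~$w$, we have
$\psi(\Phi^k(w)) \geq s(w) - \ell(w)$.
\end{enumerate}
\end{prop}

From now on, \emph{reduced}, \emph{positive} and \emph{negative} always
refer to the basis~$p,q$.

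\subsection{Flat words}

We consider piecewise linear paths in $\R^2 \setminus \Z^2$ whose
endpoints do not lie on the integer grid. A path records~$p$ when it
crosses a vertical edge of the grid to the right, $q$ when it crosses a
horizontal edge upwards, and the inverse letters in the opposite
directions. The \emph{word of the path} is the free reduction of this
record. In the universal cover, the open unit squares are the vertices of
the Cayley tree of~$F$. Hence a lifted path meets the squares and edges
along its word in the given order, and each subword of its word is the
word of a subpath.

\begin{defi}
A path is \emph{flat} if along it $X$ is non-decreasing and $Y$ is
non-increasing, or if this holds for the reversed path. A reduced word is
\emph{flat} if it is the word of a flat path.
\end{defi}

Subwords and inverses of flat words are flat. By~\eqref{eq:signs},
segments in the directions $(0,1)$ and $(1,1)$ are flat. In particular,
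single letters and the words $pq$ and~$qp$ are flat. The maps~$A^{\pm1}$
preserve flat paths.

\begin{lemma}\label{lem:flat}
There is a constant~$C > 0$ with the following property. If $w$ is an
$(a,b)$-word and $\Phi^k(w)$ is conjugate to a product of $K$ flat words
for some~$k$, then $s(w) - \ell(w) \leq CK$.
\end{lemma}

\begin{proof}
Any two points of the open unit square can be joined inside it by a
vertical, a diagonal, and a vertical segment. Hence the conjugacy class
of~$\Phi^k(w)$ is represented in the punctured torus by a loop that
consists of $4K$ flat paths. We apply~$A^{-k}$, followed by a small
translation that moves the endpoints off the grid. This shows that $w$ is
conjugate to a product of $4K$ flat words.

The corresponding $4K$ geodesic segments in the Cayley tree cover a
fundamental segment of the axis of this product. So the cyclic reduction
of~$w$ can be cut into at most $4K$ flat words. This cyclic reduction
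arises from~$w$ by replacing each~$ab$ by~$p$, each remaining~$a$
by~$pq$, and each remaining~$b$ by~$q^{-1}$. Moving each cut by at most
one letter, we thus cut the cyclic word~$w$ into at most $4K$ words~$v$
in $a$ and~$b$. The homology class of each of them is within bounded
distance of the displacement vector of a flat path.

On such a displacement vector, $\min(X,Y) \leq 0$. By~\eqref{eq:min}, the
numbers $\min(v_a,v_b) - \ell(v)$ are therefore bounded above by a
constant that only depends on~$\Phi$. The piece~$v$ contains at most
$\min(v_a,v_b)$ subwords~$ba$, and each cut destroys at most one.
Summing over the pieces gives the claim.
\end{proof}

The iterates of $(a,b)$-words have a preferred orientation:

\begin{lemma}\label{lem:chiral}
Let $w$ be an $(a,b)$-word, let $k \geq 0$, and let $v$ be a subword of a
positive power of the cyclic reduction of~$\Phi^k(w)$. Then:
\begin{enumerate}
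\item The word~$v$ contains neither $qp^{-1}$ nor~$p^{-1}q$;
\item If $v$ is negative, then $v$ is flat.
\end{enumerate}
\end{lemma}

\begin{proof}
The segments that start at $(2/3,1/3)$ with displacement $(1,1)$ and
$(0,-1)$ have the words $a$ and~$b$. So $w$ is represented by a loop
along which the form $f_0(u) := u_a + u_b$ increases. Applying~$A^k$, we
see that $v$ is the word of a path along which $f := f_0 \circ A^{-k}$
increases. The form~$f_0$ is positive on the vectors with coordinates
$(1,\sigma)$ and $(1,\sigma')$, so $f_0 = c_1X + c_2Y$ with
$c_1,c_2 > 0$. Therefore
\[ f = c_1\lambda^{-k}X + c_2\lambda^k Y,
   \qquad f(p) > 0, \qquad f(q) \leq f_0(q) < 0. \]

For~(1), a subword~$qp^{-1}$ would force the path to meet the bottom edge
of a square and later its left edge. Let $P$ be their common corner. Then
$f > f(P)$ on the bottom edge and $f < f(P)$ on the left edge, which is
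impossible. The same argument at the top right corner
excludes~$p^{-1}q$.

For~(2), the positive word~$v^{-1}$ is the word of a path along which $f$
decreases. If $v^{-1}$ is a power of~$q$, it is the word of a vertical
segment. Otherwise, choose points $z_1,\dots,z_t$, in this order along
the path, on the vertical edges that correspond to the letters~$p$. The
squares between $z_h$ and~$z_{h+1}$ form a vertical column, and the
straight segment from $z_h$ to~$z_{h+1}$ passes through the same squares.
Its displacement is $(1,\delta)$ with $\delta > -1$. Hence $X$ increases
along it by~\eqref{eq:signs}. Since $f$ decreases, so does~$Y$. We
prolong the union of these segments at both ends by a short segment in
direction $(1,1)$ and a segment in direction $(0,1)$. The result is a flat
path with word~$v^{-1}$.
\end{proof}

\subsection{Counting}

\begin{proof}[Proof of Proposition~\ref{prop:qm}]
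Let $\mathcal W$ consist of $pq^{-1}$, $q^{-1}p$, and all positive words
that are not flat. For $x \in F$, let $\ct(x)$ be the maximal number of
disjoint subwords of the reduced word~$x$ that lie in~$\mathcal W$. We set
\[ h(x) := \ct(x) - \ct(x^{-1}). \]
If there is no cancellation in the product~$xx'$, then
$\ct(xx') - \ct(x) - \ct(x')$ is $0$ or~$1$. It follows that $h$ is a
quasimorphism of defect at most~$3$. Let $\overline h$ be its
homogenisation and let $\psi := 2C\overline h$, with $C$ as in
Lemma~\ref{lem:flat}.

The only words of~$\mathcal W$ in positive powers of $\kappa$
and~$\kappa^{-1}$ are $q^{-1}p$ and $pq^{-1}$, respectively. Each occurs
once per period, so $\psi(\kappa) = 0$. The words $\Phi^k(a)$
and~$\Phi^k(q)$ are positive, and their conjugacy classes are represented
by flat straight loops. So neither their powers nor the inverses of these
have a subword in~$\mathcal W$. This proves~(1).

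For~(2), let $v$ be the cyclic reduction of~$\Phi^k(w)$ and let
$t \geq 1$. By Lemma~\ref{lem:chiral}, the word~$v^t$ contains no inverse
of a word in~$\mathcal W$. Hence $h(v^t) = \ct(v^t)$. Moreover, a subword
of~$v^t$ with no subword in~$\mathcal W$ is positive or negative, and in
both cases it is flat.

We repeatedly remove from~$v^t$ the shortest prefix that has a subword
in~$\mathcal W$. This happens at most $\ct(v^t)$ times. Each such prefix
is a flat word followed by one letter, and the final remainder is flat.
Thus $v^t$ is a product of at most $2h(v^t)+1$ flat words. Applying
Lemma~\ref{lem:flat} to~$w^t$, we obtain
\[ t \cdot \bigl(s(w) - \ell(w)\bigr) \leq C \cdot \bigl(2h(v^t)+1\bigr). \]
Dividing by~$t$ and letting $t \to \infty$ gives~(2).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Elements with irrational stable commutator length}\label{s:main}

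We treat torus bundles together with their orbifold fillings. Let
$F_r := F/\langle\!\langle \kappa^r \rangle\!\rangle$ for $r \geq 2$, and
let $F_\infty := F$. Since $\Phi$ fixes~$\kappa$, it descends to~$F_r$.
For $e \geq 1$, we set
\[ \Gamma_{r,e} := F_r \rtimes_{\Phi^e} \Z. \]
Since $A^e - 1$ is invertible over~$\Q$, every element of~$F_r$ is trivial
in $\HH_1(\Gamma_{r,e};\Q)$.

Let $D$ be the defect of the quasimorphism~$\psi$ from
Proposition~\ref{prop:qm}. We fix an integer
$N \geq \max(4D+2,\, 1/\theta)$ and set $d := N(N+1)$. For
$0 \leq i < d$ and $0 \leq j \leq 25$, let
$n_{i,j} := 100 \cdot 3^{26i+j}$. We define the \emph{legs}
\[ u_i := \kappa^{n_{i,0}}\, p\, \kappa^{n_{i,1}}\, p \cdots p\,
   \kappa^{n_{i,25}} \]
and, reading the indices of the legs modulo~$d$, the element
\[ g := \prod_{i=0}^{d-1}
   \bigl(u_i\, a\, u_i^{-1}\bigr)
   \bigl(u_{i+N+1}\, b\, u_{i+N+1}^{-1}\bigr) \in F. \]
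Finally, let $r_0 := 12 \cdot (n_{d-1,25} + 10)$.

\begin{thm}\label{thm:main}
For all $r_0 \leq r \leq \infty$ and all $e \geq 1$, we have
\[ \scl_{\Gamma_{r,e}}(g)
   = N^2 - \frac12 + \frac{N+1}{2} \cdot (1-\theta). \]
\end{thm}

Theorem~\ref{thm:intro:cusped} is the case $r = \infty$, $e = 1$,
combined with Example~\ref{ex:eight}. It will be convenient to write the
right-hand side as $d \cdot \eta/2$, where
\[ \eta := 2 - \frac{1}{N+1} - \frac{\theta}{N}. \]

\subsection{The upper bound}

Let $\Gamma := \Gamma_{r,e}$ and $B := \Z/d$. The elements $y := N+1$ and
$y' := -N$ of~$B$ have orders $N$ and $N+1$, and their sum is~$1$. We
consider
\[ g_0 := a\,y\,b\,y' \in \Gamma * B. \]
The kernel~$H$ of $\Gamma * B \to B$ is the free product of the conjugates
of~$\Gamma$ by the elements $i \in B$. We map the $i$-th factor
to~$\Gamma$ via $x \mapsto u_i x u_i^{-1}$. The resulting homomorphism
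$H \to \Gamma$ sends $g_0^d$ to~$g$. By~(S1), we have
$\scl_\Gamma(g) \leq d \cdot \scl_{\Gamma * B}(g_0)$. So the upper bound
follows from:

\begin{prop}\label{prop:upper}
We have $\scl_{\Gamma * B}(g_0) \leq \eta/2$.
\end{prop}

\begin{proof}
For $k \in \Z$, the element $\Phi^k(p)$ is primitive, and $X$ and~$Y$ are
positive on it. So both of its coordinates in the basis $a,b$ are
positive. By the description of primitive elements~\cite{CMZ}, it is
conjugate to an $(a,b)$-word~$w_k$ in which the rarer letter never occurs
twice in a row, cyclically. Thus \eqref{eq:min} gives
\[ s(w_k) = \ell(w_k) + \lambda^{-|k|} \cdot (1-\theta). \]

Let $k$ be a large multiple of~$e$. The word~$w_k$ has more letters~$a$
than~$b$, and the opposite holds for~$w_{-k}$. Hence some positive
integral combination~$W$ of $w_k$ and~$w_{-k}$ has the same number~$\nu$
of letters $a$ and~$b$. As $k \to \infty$, the number of words in~$W$
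is~$o(\nu)$. So the total number~$s$ of subwords~$ba$ in~$W$ is
$\theta\nu + o(\nu)$. Both words are conjugate to~$p$ in~$\Gamma$, whence
$\scl_\Gamma(W) = o(\nu)$. After replacing $W$ by a multiple, we may
assume that $Nd$ divides $\nu$ and~$s$, and that $W$ has an admissible
surface~$S_0$ of degree~$1$, without closed components, such that
$-\chi(S_0) \leq o(\nu)$.

The cyclic words $(yy')^N y'$, $y^N$ and $(y')^{N+1}$ are trivial in~$B$.
We take discs with these boundary words, in the respective numbers
\[ \frac{\nu-s}{N}, \qquad \frac{s}{N}, \qquad
   \frac{1}{N+1}\Bigl(s - \frac{\nu-s}{N}\Bigr). \]
The last number is positive for large~$k$, because $N\theta \geq 1$. In
total, there are $\nu/(N+1) + s/N$ discs. The pairs of consecutive
letters on~$\partial S_0$ and on the discs occur in the following
numbers:
\begin{equation}\label{eq:table}
\begin{array}{l|cccc}
\text{pair on } \partial S_0 & ab & ba & aa & bb \\
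\text{pair on the discs} & yy & y'y' & y'y & yy' \\ \hline
\text{number of each} & s & s & \nu-s & \nu-s
\end{array}
\end{equation}
We insert an arc mapping to the base point between any two consecutive
letters. We then glue the arcs of~$S_0$ to the arcs of the discs,
according to the columns of~\eqref{eq:table}. Gluing the arc of a
pair~$x_1x_2$ to the arc of a pair~$x_3x_4$ creates the pairs $x_1x_4$
and~$x_3x_2$. So the boundary of the resulting surface~$S$ only contains
the pairs $ay$, $yb$, $by'$ and~$y'a$. Therefore $S$ is admissible of
degree~$\nu$ for~$g_0$. It has no disc components, since $g_0$ has
infinite order. Moreover,
\[ -\chi(S) = 2\nu - \frac{\nu}{N+1} - \frac{s}{N} - \chi(S_0)
   \leq \eta\nu + o(\nu). \qedhere \]
\end{proof}

\subsection{Reduction to the fibre}

Since $\Gamma_{r,e} \leq \Gamma_{r,1}$, it suffices to prove the lower
bound for~$e = 1$. Let $z$ be the rational combination of $a$ and~$q$ such
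that $g + z - \Phi(z)$ is trivial in $\HH_1(F;\Q)$. For $m \geq 1$, we set
\[ c_m := \sum_{k=0}^{m-1} \Phi^k(g) + z - \Phi^m(z). \]

\begin{lemma}\label{lem:fibre}
We have $\scl_{\Gamma_{r,1}}(g) \geq \limsup_{m \to \infty}
\scl_{F_r}(c_m)/m$.
\end{lemma}

\begin{proof}
We realise $B\Gamma_{r,1}$ as a mapping torus of~$BF_r$. Let $S$ be an
admissible surface of degree~$n$ for~$g$, with boundary in one fibre and
transverse to another fibre. After a homotopy, no circle in the preimage
of the latter bounds a disc in~$S$. Cutting along these circles gives a
rational chain~$z'$ in~$F_r$ with
\[ \scl_{F_r}\bigl(g + z' - \Phi(z')\bigr) \leq \frac{-\chi^-(S)}{2n}. \]
Since $A - 1$ is invertible over~$\Q$, the chain $z - z'$ is trivial in
rational homology. We have
\[ c_m = \sum_{k=0}^{m-1} \Phi^k\bigl(g + z' - \Phi(z')\bigr)
   + (z-z') - \Phi^m(z-z'). \]
Hence $\scl_{F_r}(c_m) \leq m \cdot (-\chi^-(S))/(2n) +
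2\scl_{F_r}(z-z')$, and the claim follows.
\end{proof}

\subsection{The lower bound}

By Lemma~\ref{lem:fibre}, the following completes the proof of
Theorem~\ref{thm:main}:

\begin{prop}\label{prop:lower}
For all $m \geq 1$ and $r_0 \leq r \leq \infty$, we have
$\scl_{F_r}(c_m) \geq md \cdot \eta/2$.
\end{prop}

\begin{proof}
Let $S$ be an admissible surface of degree~$n$ for~$c_m$, without closed
components, and let $\nu := nmd$. We show that $-\chi(S) \geq \eta\nu$.

The boundary circles that belong to $z - \Phi^m(z)$ are called
\emph{auxiliary}. A circle that belongs to~$\Phi^k(g)$ has
\emph{level}~$k$, and we label it by the appropriate power of the formal
word
\[ \prod_{i=0}^{d-1} u_i\; a\; u_i^{-1}\; y\;
   u_{i+N+1}\; b\; u_{i+N+1}^{-1}\; y'. \]
At level~$k$, a symbol $x \in \{a,b,u_i^{\pm1}\}$ stands for~$\Phi^k(x)$.
The symbols $y$ and~$y'$ stand for $1 \in F$. They only record that the
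index of the leg changes by $N+1$ and by~$-N$, respectively. Altogether,
each of $a$, $b$, $y$, $y'$ occurs $\nu$ times, and there are $4\nu$
occurrences of legs.

A \emph{matching} is a set~$\mu$ of disjoint pairs, each consisting of an
occurrence of some~$u_i$ and an occurrence of~$u_i^{-1}$ of the same
level. For each pair, we replace $x_1 u_i x_2$ and $x_3 u_i^{-1} x_4$ by
$x_1x_4$ and~$x_3x_2$. This turns the labelled circles into \emph{derived
circles}, each of which has a level. There are three types:
\begin{itemize}
\item \emph{inner} circles, which only contain $a$ and~$b$;
\item \emph{outer} circles, which only contain $y$ and~$y'$;
\item \emph{mixed} circles, which contain unmatched legs.
\end{itemize}
On a mixed circle, each $u_i$ is followed by an $(a,b)$-word and then
by~$u_i^{-1}$. Each $u_i^{-1}$ is followed by a word in $y,y'$ and then by
some~$u_{i'}$. The two pairs of letters created by an element of~$\mu$
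form a column of~\eqref{eq:table}.

A \emph{filling} consists of a matching~$\mu$ and a compact oriented
surface~$T$ that maps to the rose of~$F$, subject to two conditions. First,
$\partial T$ consists of the derived circles, the auxiliary circles, and a
number~$\rho \geq 0$ of \emph{relator circles} labelled~$\kappa^{\pm r}$,
where $\rho = 0$ if $r = \infty$. Second, every component of~$T$ contains
a derived or an auxiliary circle. The \emph{cost} of the filling is
\[ |\mu| - \chi(T) - \rho. \]

We map $S$ to the presentation complex of~$F_r$ and remove discs around
the preimages of a generic point of the $2$-cell, if there is one. This
gives a filling with empty matching and cost~$-\chi(S)$. The cost is
bounded below, since $\chi(T) + \rho$ is at most the number of derived
and auxiliary circles. We choose a filling of minimal cost. Subject to
this, we maximise~$|\mu|$, and then we minimise~$\rho$. It suffices to
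show that this filling has cost at least~$\eta\nu$.

A \emph{bridge} is a properly embedded arc in~$T$ with null-homotopic
image that joins corresponding points of an unmatched~$u_i$ and an
unmatched~$u_i^{-1}$ of the same level. Cutting along a bridge and adding
this pair to~$\mu$ gives a filling of the same cost. So our filling has no
bridge.

\begin{claim}\label{claim:form}
We may assume that $T$ is the disjoint union of a fatgraph~$T_1$ and one
disc for each outer circle.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:form}]
On a mixed circle, consecutive legs $u_i^{-1}$ and~$u_{i'}$ have
$i \neq i'$. Otherwise, a boundary-parallel arc would be a bridge. Hence a
mixed circle of level~$k$ represents a product
$\kappa^{m_1}x_1 \cdots \kappa^{m_t}x_t$. Here each~$x_h$ is
$\Phi^k(w)^{\pm1}$ for an $(a,b)$-word~$w$; recall that $p = ab$. Each
exponent~$m_h$ is of the form
\begin{equation}\label{eq:exponents}
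\pm n_{i,j} \ \text{ with } j \geq 1, \qquad\text{or}\qquad
n_{i',0} - n_{i,0} \ \text{ with } i \neq i'.
\end{equation}
The~$x_h$ are non-trivial in homology, so Lemma~\ref{lem:runs} applies.
In particular, mixed circles are non-trivial in~$F$. The same holds for
inner, auxiliary, and relator circles.

We now apply Lemma~\ref{lem:culler}. A compression increases $\chi(T)$
by~$2$. If it splits off a component without derived or auxiliary
circles, we discard that component. Capping off its relator circles would
give a connected closed surface, so it contributes at most~$2$ to
$\chi(T) + \rho$. Thus neither the cost nor~$\rho$ increases, and the
filling remains optimal.
\end{proof}

Let $U$ be the number of unmatched legs, let $E$ be the number of outer
circles, and let $s$ be the number of pairs~$ba$ on the derived circles.
The cost of our filling is
\begin{equation}\label{eq:cost}
2\nu - \frac U2 - E - \chi(T_1) - \rho.
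\end{equation}

\begin{claim}\label{claim:corners}
We have $-\chi(T_1) \geq 2(U + \rho)$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:corners}]
It suffices to find $12$ corners on each unmatched leg and on each
relator circle. We use the terminology of Appendix~\ref{appx}. By
Lemma~\ref{lem:runs}, inner and auxiliary circles have no long runs, and
the long runs of a mixed circle correspond to its
exponents~\eqref{eq:exponents}. A long run determines its exponent,
since all exponents are multiples of~$100$. Moreover, a difference of two
powers of~$3$ is not a power of~$3$. So a run with
exponent~$\pm n_{i,j}$, where $j \geq 1$, is always the $j$-th run of an
occurrence of~$u_i^{\pm1}$.

Consider an unmatched leg $u_i^{\pm1}$ of level~$k$. For
$j \in \{2,4,\dots,24\}$, let $I_j$ be the interval from the middle of its
run number $j-1$ to the middle of its run number~$j+1$. These $12$
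intervals have disjoint interiors. Suppose that $I_j$ has no corner in
its interior. Then it faces an interval that spells the inverse word.
That interval contains a complete run with exponent~$\mp n_{i,j}$ between
two other long runs. Hence it lies on a mixed circle, in an
unmatched leg~$u_i^{\mp1}$ of some level~$k'$.

We lift the band between the two intervals to the Cayley tree, and we
read both legs in the direction of~$u_i$. Let $P,P' \in F$ be the vertices
at which their factors~$\kappa^{n_{i,j}}$ begin. The $j$-th runs of the two
legs lie on a common axis, so $P' = P\kappa^h$ for some~$h \in \Z$. The
same holds for the next runs, whence
\[ \kappa^h \cdot \Phi^{k'}(p) = \Phi^k(p) \cdot \kappa^{h'} \]
for some~$h' \in \Z$. Passing to homology gives $k = k'$. Since
$\langle\kappa\rangle$ is malnormal and does not contain~$\Phi^k(p)$, we
get $h = 0$. So the two legs lift to the same path. We take an arc across
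the band and slide its endpoints to corresponding points of the two legs.
This is a bridge, a contradiction.

Now divide a relator circle into $12$ disjoint intervals of length at
least $4n_{d-1,25} + 40$, which is possible since $r \geq r_0$. These
intervals are longer than every run on a derived or auxiliary circle. So
if one of them has no corner in its interior, then it faces a relator
circle of the opposite sign. Cutting across the band merges the two
circles into a circle that is trivial in~$F$, and we cap it off. This
increases $\chi(T)$ by~$2$ and decreases $\rho$ by~$2$, contradicting the
minimality of~$\rho$.
\end{proof}

\begin{claim}\label{claim:inner}
We have $s - \theta\nu \leq D \cdot \bigl(-\chi(T_1) + 2U\bigr)$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:inner}]
We evaluate~$\psi$ on~$\partial T_1$ and use Proposition~\ref{prop:qm}.
Auxiliary and relator circles contribute~$0$. We split the mixed circles
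into their legs and their maximal $(a,b)$-words, at a total error of at
most~$2UD$. For each level and each~$i$, there are as many
unmatched~$u_i$ as unmatched~$u_i^{-1}$. So the contributions of the legs
cancel. The $(a,b)$-words on the inner and mixed circles contain $\nu$
letters~$a$, $\nu$ letters~$b$, and $s$ pairs~$ba$. Hence they contribute
at least $s - \nu\ell(ab) = s - \theta\nu$. We conclude by~(S2).
\end{proof}

\begin{claim}\label{claim:outer}
We have $E \leq \nu/(N+1) + (s+U)/N$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:outer}]
Consider an outer circle, or a maximal word in $y,y'$ on a mixed circle.
If it contains $\alpha$ letters~$y$, $\beta$ letters~$y'$, and $\gamma$
pairs~$yy'$, we give it the weight
\[ \frac{\alpha - \gamma}{N} + \frac{\beta}{N+1} \geq 0. \]
On an outer circle, the index of the leg returns to its initial value. So
$N$ divides~$\alpha$ and $N+1$ divides~$\beta$. Its weight is therefore at
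least~$1$: this is clear if $\beta > 0$, and otherwise $\gamma = 0$ and
$\alpha \geq N$.

By~\eqref{eq:table}, the derived circles have as many pairs~$yy'$ as
pairs~$bb$. Each~$b$ is followed by~$a$, by~$b$, or by an unmatched leg.
So there are at least $\nu - s - U$ pairs~$yy'$, and the total weight is
at most $(s+U)/N + \nu/(N+1)$.
\end{proof}

By Claims~\ref{claim:outer} and~\ref{claim:inner}, the
cost~\eqref{eq:cost} is at least
\[ \eta\nu + \Bigl(1 - \frac DN\Bigr) \cdot \bigl(-\chi(T_1)\bigr)
   - \Bigl(\frac12 + \frac{1+2D}{N}\Bigr) \cdot U - \rho. \]
Since $N \geq 4D+2$, this is at least $\eta\nu - \chi(T_1)/2 - U - \rho$.
By Claim~\ref{claim:corners}, the cost is at least~$\eta\nu$.
\end{proof}

\begin{rem}
It follows that equality holds in Proposition~\ref{prop:upper}. For the
figure-eight knot group~$\Gamma$ and large~$N$, the word $ayby'$ of four
syllables in $\Gamma * \Z/N(N+1)$ thus has stable commutator length
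\[ 1 - \frac1{2N} - \frac1{2(N+1)} + \frac1{2\sqrt5\,N}. \]
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Closed hyperbolic $3$-manifolds}\label{s:closed}

We now pass to a torsion-free subgroup of finite index
in~$\Gamma_{r,e}$. We choose it so that the loop~$g$ has connected
preimage.

\begin{thm}\label{thm:closed}
Let $\mathbb K$ be a real quadratic field. There exist a closed
orientable hyperbolic $3$-manifold~$M$ that fibres over the circle, and
an element of $[\pi_1(M),\pi_1(M)]$ whose stable commutator length lies in
$\mathbb K \setminus \Q$.
\end{thm}

\begin{proof}
The field~$\mathbb K$ contains a unit $\lambda > 1$ of norm~$1$. We choose
$\Phi$ such that $A$ has trace $\lambda + \lambda^{-1}$, and we let $g$ be
as in Section~\ref{s:main}. By~\eqref{eq:theta}, the value in
Theorem~\ref{thm:main} lies in $\mathbb K \setminus \Q$.

Let $F$ act on $\Z[t^{\pm1}]$, with $p$ acting by $x \mapsto x+1$ and $q$
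acting by $x \mapsto tx$. Then $\kappa$ is the translation by~$1-t$. The
exponent sums of $p$ and~$q$ in~$g$ are $d$ and~$0$. So $g$ is the
translation by a Laurent polynomial~$Q$ with $Q(1) = d \neq 0$. We choose
an integer $\omega \geq 2$ with $Q(\omega) \neq 0$. We then choose a prime
$r \geq r_0$ that divides neither $\omega(\omega-1)$ nor the numerator
of~$Q(\omega)$. Setting $t = \omega$, we obtain an action of~$F_r$
on~$\Z/r$ in which both $\kappa$ and~$g$ act as $r$-cycles.

Let $H \leq F_r$ be the stabiliser of~$0$. The group~$F_r$ is the orbifold
fundamental group of a torus with one cone point of order~$r$, and
$\kappa$ acts as an $r$-cycle. Hence $H$ is the fundamental group of a
closed surface~$\Sigma$, namely an $r$-fold cover of the torus that is
fully ramified over one point. Since $F_r$ has only finitely many
subgroups of index~$r$, some power~$\Phi^e$ preserves~$H$. Its restriction
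to~$H$ is induced by a lift of~$A^e$ to~$\Sigma$, and this lift is
pseudo-Anosov. By Thurston's theorem~\cite{Thurston}, its mapping
torus~$M$ is a closed hyperbolic $3$-manifold.

The group $\pi_1(M) = H \rtimes_{\Phi^e} \Z$ has index~$r$
in~$\Gamma_{r,e}$, and $g$ permutes its cosets transitively. By~(S1), we
have
\[ \scl_{\pi_1(M)}(g^r) = r \cdot \scl_{\Gamma_{r,e}}(g)
   \in \mathbb K \setminus \Q. \]
In particular, this number is finite. So some positive power of~$g^r$ lies
in the commutator subgroup of~$\pi_1(M)$, and this power is the required
element.
\end{proof}

Our construction relies on the exponential distortion of the fibre. In a
closed surface group, all finitely generated subgroups are undistorted, so
the following well-known problem requires a different method:

\begin{quest}\label{q:surface}
Is stable commutator length rational in closed surface groups?
\end{quest}

On the other hand, every hyperbolic $3$-manifold of finite volume is
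virtually fibred, which suggests:

\begin{quest}
Does stable commutator length take irrational values in the fundamental
group of every hyperbolic $3$-manifold of finite volume? Can it be
transcendental in a hyperbolic group?
\end{quest}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Runs of the commutator}\label{appx}

A \emph{run} of a reduced word, or of a cyclically reduced cyclic word, is
a maximal subword that is also a subword of a power of $\kappa$
or~$\kappa^{-1}$. A run is \emph{long} if it has more than $14$ letters.

In the Cayley tree, runs lie on translates of the axis of~$\kappa$, which
we simply call \emph{axes}. The stabiliser of the axis of~$\kappa$ is
$\langle\kappa\rangle$. The eight cyclic subwords of length~$2$ of
$\kappa$ and~$\kappa^{-1}$ are pairwise distinct. Hence two distinct axes
share at most one edge.

\begin{lemma}\label{lem:runs}\hfill
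\begin{enumerate}
\item Let $w$ be an $(a,b)$-word and let $k \geq 0$. The runs of the
cyclic reduction of~$\Phi^k(w)$ have at most $4$ letters. The runs of the
reduced word~$\Phi^k(w)$ have at most $12$ letters.
\item Let $x_1,\dots,x_t \in F \setminus \langle\kappa\rangle$ have runs
of at most $12$ letters, and let $m_1,\dots,m_t$ be non-zero multiples
of~$100$. Then the cyclic reduction of
$\kappa^{m_1}x_1 \cdots \kappa^{m_t}x_t$ has exactly $t$ long runs. The
$h$-th of them lies on the axis traced by~$\kappa^{m_h}$ and has the same
direction. Its length differs from~$4|m_h|$ by at most~$26$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every subword of length~$5$ of a power of $\kappa$ or~$\kappa^{-1}$
contains $qp^{-1}$ or~$p^{-1}q$. So the first statement in~(1) follows
from Lemma~\ref{lem:chiral}.

For the second statement, let $v := \Phi^k(a)$, which is a positive word.
For large~$j$, the reduced word $x := \Phi^k(a^j w a^j)$ begins and ends
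with a positive letter. It is therefore cyclically reduced, and its runs
have at most $4$ letters. The reduced word $\Phi^k(w) = v^{-j} x v^{-j}$
is a concatenation of at most three subwords of $v^{-j}$ and~$x$. Hence
its runs have at most $12$ letters.

For~(2), we lift the cyclic word to a path in the Cayley tree. Let
$\Lambda_h$ be the axis traced by~$\kappa^{m_h}$. We have
$\Lambda_h \neq \Lambda_{h+1}$, because
$x_h \notin \langle\kappa\rangle$. The geodesic segment~$x_h$ leads from
$\Lambda_h$ to~$\Lambda_{h+1}$, and it shares at most $12$ edges with each
of them. The two axes share at most one edge. So the reduced path
leaves~$\Lambda_h$ within distance~$13$ of the end of~$\kappa^{m_h}$, and
it enters~$\Lambda_{h+1}$ within distance~$13$ of the beginning
of~$\kappa^{m_{h+1}}$. Since $4|m_h| \geq 400$, the cancellations at
different places do not interact. This gives the $t$ long runs. Any other
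run consists of a subword of some~$x_h$ and at most one edge from each of
the two adjacent long runs, so it has at most $14$ letters.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
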